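\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Sp}{S^{\kappa-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ps}{\partial_s}
\newcommand{\dx}{\,dx}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Supercritical stationary polyharmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary extrinsic polyharmonic maps of order $m$ on domains of dimension $n>2m$.
Our main result is that every such map into a round sphere is smooth outside a closed set of zero $(n-2m)$-dimensional Hausdorff measure.
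This extends the theorems of Evans ($m=1$) and of Chang, Wang, and Yang ($m=2$) to all orders.
The obstacle to this extension has been the lack of a monotonicity formula.
We also determine all pairs $(m,n)$ for which the monotonicity inequality holds; for $m=3$ it holds precisely when $n\leq 30$.
For each of the remaining pairs we exhibit an energy minimizing map into the circle which winds infinitely often near a point, and whose tangent maps there are neither homogeneous nor unique.

\medskip
\noindent\textbf{Mathematics Subject Classification}
\hspace{1ex}
58E20 $\cdot$ 35J48 $\cdot$ 35B65 $\cdot$ 35B45 $\cdot$ 49N60
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity of (extrinsic) polyharmonic maps above the critical dimension.
We begin by recalling the notions of solution involved.

Fix integers $m\geq 2$ and $n>2m$.
Let $\Omega\subset\R^n$ be open, and let $\cN\subset\R^\kappa$ be a smooth compact submanifold without boundary.
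Our main example is the unit sphere $\Sp$, $\kappa\geq2$.
The \emph{$m$-energy} of $u\in H^m(\Omega;\cN)$ is
\begin{equation*}
E_m(u;\Omega)=\int_\Omega|D^mu|^2\dx .
\end{equation*}
The map $u$ is \emph{weakly polyharmonic} if it satisfies the Euler--Lagrange equation
\begin{equation}\label{EL}
\int_\Omega D^mu\cdot D^m\varphi\dx=0
\end{equation}
for all compactly supported $\varphi\in H^m\cap L^\infty(\Omega;\R^\kappa)$ with $\varphi(x)\in T_{u(x)}\cN$ almost everywhere.
It is \emph{stationary} if, in addition,
\begin{equation}\label{Inner}
\frac{d}{dt}\Big|_{t=0}E_m\big(u\circ(\mathrm{id}+tX);\Omega\big)=0
\quad\text{for all }X\in C^\infty_c(\Omega;\R^n).
\end{equation}
Minimizers of $E_m$ for given boundary data are stationary.

\begin{remark}
These notions do not change if $|D^mu|^2$ is replaced by $|\Delta^{m/2}u|^2$ for even $m$, or by $|D\Delta^{(m-1)/2}u|^2$ for odd $m$, since the difference is a null Lagrangian.
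\end{remark}

We measure the size of $u$ on a ball by the scale invariant quantity
\begin{equation*}
\Theta(y,r)=\sum_{j=1}^m r^{2j-n}\int_{B_r(y)}|D^ju|^2\dx,
\qquad
\Theta(r)=\Theta(0,r).
\end{equation*}
Our primary result is partial regularity for sphere-valued maps, with no restriction on the order or on the dimensions.

\begin{theorem}\label{MainRegularity}
There is an $\eps_*=\eps_*(m,n,\kappa)>0$ with the following property.
If $u\in H^m(\Omega;\Sp)$ is stationary, $B_r(y)\subset\Omega$, and $\Theta(y,r)\leq\eps_*$, then $u$ is smooth in $B_{r/2}(y)$.
Consequently, every stationary $u\in H^m(\Omega;\Sp)$ is smooth outside a relatively closed set $\Sigma\subset\Omega$ with $\cH^{n-2m}(\Sigma)=0$.
\end{theorem}

For harmonic maps this is due to Evans \cite{Evans}, and for biharmonic maps to Chang, Wang, and Yang \cite{CWY}.
These results were extended to general targets by Bethuel \cite{Bethuel} and by Wang \cite{Wang}, respectively; see also Struwe \cite{Struwe}.
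All of these proofs start from a monotonicity formula, see \cite{Price,CWY,Angelsberg}.
Its purpose is to bound $\Theta$ at small scales, and to bound the radial derivative in a scale invariant norm.
For a map on $B_1$ these two conclusions are expressed by the \emph{monotonicity inequality}
\begin{equation}\label{Mono}
\sup_{0<r\leq1}\Theta(r)+\sum_{j=0}^{m-1}\int_{B_1}|x|^{2j-n}\,|D^j(x\cdot Du)|^2\dx\leq C\,\Theta(1).
\end{equation}

Our other two results decide when \eqref{Mono} is true.
We call the pair $(m,n)$ \emph{resonant} if there is a $\xi>0$ such that
\begin{equation}\label{Phase}
\gamma(\xi):=\sum_{j=0}^{m-1}\Big(\arctan\frac{n-2m+2j}{\xi}-\arctan\frac{2j}{\xi}\Big)=\pi .
\end{equation}
A \emph{tangent map} of $u$ at the origin is a weak $H^m_{\mathrm{loc}}(\R^n)$ limit of maps $u(r_i\,\cdot)$ with $r_i\to0$.

\begin{theorem}\label{MainMono}
Suppose that $(m,n)$ is not resonant.
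Then, for every target $\cN$, all stationary $u\in H^m(B_1;\cN)$ satisfy \eqref{Mono}, with $C$ independent of $u$.
In particular, tangent maps exist and are homogeneous of degree zero.
\end{theorem}

In the resonant case \eqref{Mono} fails, even for minimizers.

\begin{theorem}\label{MainWinding}
Suppose that $\xi>0$ solves \eqref{Phase}, and let
\begin{equation*}
u(x)=\big(\cos(\xi\log|x|),\ \sin(\xi\log|x|),\ 0,\dots,0\big).
\end{equation*}
Then $u$ is the unique minimizer of $E_m$ among all $v\in H^m(B_1;\Sp)$ with $v-u\in H^m_0$.
The left hand side of \eqref{Mono} is infinite.
The tangent maps of $u$ at the origin are exactly the compositions of $u$ with the rotations of the first two coordinates, and none of them is homogeneous.
\end{theorem}

Dilating this map has the same effect as rotating the target.
Hence any quantity that is invariant under both operations takes the same value at all scales, although $\p_ru$ vanishes nowhere.
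So no choice of boundary terms can produce a monotonicity formula of the usual kind for a resonant pair.
The example also shows that Simon's theorem \cite{Simon}, on the uniqueness of tangent maps at isolated singularities of minimizing harmonic maps into analytic targets, does not extend to any order $m\geq3$.

The next lemma, proved in the Appendix, makes \eqref{Phase} more concrete.

\begin{lemma}\label{ListLem}
\begin{enumerate}
\item If $m=2$ or $n\leq 2m+4$, then $(m,n)$ is not resonant.
\item The pair $(3,n)$ is resonant if and only if $n\geq31$.
\item If $m\geq3$ and $n\geq 2m+25$, then $(m,n)$ is resonant.
\item For all sufficiently large $m$, the pair $(m,n)$ is resonant if and only if $n\geq2m+5$.
\end{enumerate}
\end{lemma}

We now describe the closest earlier work for $m\geq3$.
In the critical dimension $n=2m$ no monotonicity is needed.
There, weakly polyharmonic maps were shown to be smooth by Goldstein, Strzelecki, and Zatorska-Goldstein \cite{GSZ} for spheres, and by Gastel and Scheven \cite{GS} in general.
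For $n>2m$, Angelsberg and Pumberger \cite{AP} prove regularity under additional hypotheses of higher integrability and of smallness in a Morrey norm.
Gastel \cite{Gastel} proves partial regularity for minimizers when $\pi_1(\cN)=\dots=\pi_{2m-1}(\cN)=0$.
Blatt \cite{Blatt} finds a monotonicity formula for $m=3$ and $n\leq20$.
We know of no earlier partial regularity theorem for stationary maps of general order, and of no earlier example in which monotonicity fails.
We do not prove the analogue of Theorem \ref{MainRegularity} for general targets; our proof uses the symmetries of the sphere.

Our use of a logarithmic variable follows Cooper's study \cite{Cooper} of equivariant biharmonic maps in dimension four, where the missing tool is the maximum principle.
Cooper passes to the variable $s=\log r$, in which the equation is autonomous.
He controls the orbits near the constant map by linearizing, and then confines them to positive invariant sets on which the equation can be traded for simpler inequalities.
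Here the missing tool is monotonicity.
We assume no symmetry, so the phase space is infinite dimensional, and we work in a trapping region around the constant maps.
In this region we recover \eqref{Mono} for every pair $(m,n)$.
Cooper also shows that his solutions, unlike their harmonic counterparts, can wind around the target arbitrarily often.
Theorem \ref{MainWinding} identifies winding as the exact obstruction to \eqref{Mono} outside the trapping region.

We borrow several further ideas.
The use of conservation laws for the regularity of sphere-valued maps goes back to H\'elein \cite{Helein}, and appears in the polyharmonic setting in \cite{GSZ}.
The passage from smallness at all scales to decay follows the scheme of \cite{Evans}.
The proof of minimality in Theorem \ref{MainWinding} is the computation of J\"ager and Kaul \cite{JK}.
Oscillation in a logarithmic variable is a known source of counterexamples, see Kozlov \cite{Kozlov} for ODE of high order and Frehse \cite{Frehse} for linear equations with complex coefficients.

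The paper is arranged as follows.
Section \ref{IdentitySect} draws the first consequences of \eqref{EL} and \eqref{Inner}.
In Section \ref{LogSect} we pass to the logarithmic variable, state the trapping theorem, and explain our strategy.
That theorem and Theorem \ref{MainMono} are proved in Section \ref{TrapSect}, and Theorems \ref{MainRegularity} and \ref{MainWinding} in Section \ref{RegSect}.
Two technical proofs are postponed to the Appendix.

{\bf Notation.}
We put $d=n-2m\geq1$ and $B_r=B_r(0)$.
Positive constants $c$ and $C$ depend only on $m$, $n$, and the target, unless further dependence is displayed, and may change from line to line.
A product $S*T$ is a bilinear expression with constant coefficients.
We often use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|D^jv\|_{L^{2m/j}(B_1)}\leq C\big(\|v\|_{L^\infty(B_1)}+\|D^mv\|_{L^2(B_1)}\big),\qquad 1\leq j\leq m,
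\end{equation}
which also shows that $H^m\cap L^\infty(B_1)$ is an algebra.

\section{The variational identities}\label{IdentitySect}

This section contains a weighted estimate which follows from \eqref{Inner}, and the conservation law which follows from \eqref{EL} when the target is a sphere.

We start with two elementary facts.
First,
\begin{equation}\label{Doubling}
\Theta(y',r')\leq(r/r')^n\,\Theta(y,r)\quad\text{if }B_{r'}(y')\subset B_r(y).
\end{equation}
Second, for $u\in H^m(B_1;\cN)$, Poincar\'e's inequality bounds $\iint|u(x)-u(y)|^2\,dx\,dy$ by $C\int|Du|^2$.
Hence there is a $p\in\cN$ with $\|u-p\|_{L^2(B_1)}\leq C\|Du\|_{L^2(B_1)}$.
We call $p$ a \emph{base point} of $u$.
It satisfies $\|u-p\|^2_{H^m(B_1)}\leq C\Theta(1)$.

For an $\R^\kappa$-valued $f\in H^m$, let $S_X(f)=-\frac{d}{dt}\big|_{t=0}E_m(f\circ(\mathrm{id}+tX))$.
The chain rule and a change of variables give
\begin{equation}\label{SX}
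\begin{aligned}
S_X(f)=\int\Big(&\dv X\,|D^mf|^2-2m\sum_{i,j}\p_iX^j\,\p_iD^{m-1}f\cdot\p_jD^{m-1}f\\
&+\sum_{l=2}^mD^lX*D^{m+1-l}f*D^mf\Big)\dx .
\end{aligned}
\end{equation}
We use \eqref{SX} as the definition of $S_X(f)$ whenever the integral converges absolutely.
If $f$ is smooth and compactly supported, and $X$ is smooth near its support, then
\begin{equation}\label{SXSmooth}
S_X(f)=-2\int(-\Delta)^mf\cdot(X\cdot Df)\dx .
\end{equation}

For suitable radial fields the top order part of \eqref{SX} has a good sign.
This gives the following estimate.

\begin{lemma}\label{WeightLem}
Suppose that $v\in H^m(B_1;\R^\kappa)$ and $S_X(v)=0$ for all $X\in C^\infty_c(B_1;\R^n)$.
Let $\delta,\theta\in(0,1]$ and $\rho(x)=(|x|^2+\theta^2)^{1/2}$.
Then
\begin{equation*}
\sum_{j=0}^m\int_{B_1}\rho^{\delta+2j-n}|D^jv|^2\dx
\leq C(\delta)\Big(\int_{B_{1/2}}\rho^{\delta-n}|v|^2\dx+\|v\|_{H^m(B_1)}^2\Big).
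\end{equation*}
\end{lemma}

\begin{proof}
Put $I_j=\int_{B_{1/2}}\rho^{\delta+2j-n}|D^jv|^2\dx$ and $H=\|v\|^2_{H^m(B_1)}$.
On $B_1\setminus B_{1/2}$ the function $\rho$ is comparable to one, so it suffices to estimate the $I_j$.

Let $\phi=\rho^{\delta-d}$, regarded as a function of $r=|x|$, and let $X=\eta\phi\,x$, where $\eta\in C^\infty_c(B_1)$ equals one on $B_{1/2}$.
Since $\delta\leq d$, we have $(\delta-d)\phi\leq r\phi'\leq0$.
On $B_{1/2}$ the first two terms in \eqref{SX} therefore add up to
\begin{equation*}
(d\,\phi+r\phi')|D^mv|^2-2m\,r\phi'\,|\p_rD^{m-1}v|^2\geq\delta\phi|D^mv|^2 .
\end{equation*}
Moreover, $|D^lX|\leq C\phi\rho^{1-l}$ for $l\leq m$.
Hence
\begin{equation*}
\delta I_m\leq C\sum_{j=1}^{m-1}(I_jI_m)^{1/2}+CH .
\end{equation*}
Cover $B_{1/2}$ with bounded overlap by balls $B_{\rho(y)/4}(y)$, $y\in B_{1/2}$.
These lie in $B_1$, and on each of them $\rho$ is comparable to $\rho(y)$.
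Summing the usual $L^2$ interpolation inequality over these balls gives $I_j\leq\sigma I_m+C(\sigma)(I_0+H)$ for $j<m$ and all $\sigma>0$.
The lemma follows on taking $\sigma$ small in terms of $\delta$.
\end{proof}

If $u\in H^m(B_1;\cN)$ is stationary, we may take $v=u$, which is bounded, and let $\theta\to0$.
For every $\delta\in(0,1]$ this yields
\begin{equation}\label{Crude}
\sum_{j=0}^m\int_{B_1}|x|^{\delta+2j-n}|D^ju|^2\dx+\sup_{0<r\leq1}r^\delta\Theta(r)\leq C(\delta)\big(1+\Theta(1)\big).
\end{equation}

We turn to the conservation law.
Let $G\subset B_1$ be open, $\psi\in C^\infty_c(G;\R)$, and let $\Lambda$ be a skew-symmetric $\kappa\times\kappa$ matrix of operator norm at most one.
Define the symmetric bilinear form
\begin{equation*}
b(f,h)=\int\big(D^mf\cdot D^m(\psi\Lambda h)+D^mh\cdot D^m(\psi\Lambda f)\big)\dx .
\end{equation*}
The point of the next lemma is that $b$ needs one derivative less than it appears to.
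This allows us to differentiate the conservation law along dilations.

\begin{lemma}\label{ConsLem}
The form $b$ extends to $H^m(G)\times H^{m-1}(G)$, with
\begin{equation}\label{bBound}
|b(f,h)|\leq C\|\psi\|_{C^{m+1}}\|f\|_{H^m(G)}\|h\|_{H^{m-1}(G)} .
\end{equation}
For constant $p\in\R^\kappa$,
\begin{equation}\label{bConst}
b(p,h)=\int(h\cdot\Lambda p)\,(-\Delta)^m\psi\dx .
\end{equation}
If $u\in H^m(B_1;\Sp)$ is weakly polyharmonic, then $b(u,u)=0$ and $b(u,x\cdot Du)=0$.
\end{lemma}

\begin{proof}
Expand by Leibniz' rule.
The two terms in which $\psi$ is not differentiated cancel, because $\Lambda$ is skew.
The others are of the form $D^l\psi*D^mf*D^{m-l}h$ or $D^l\psi*D^{m-l}f*D^mh$, with $1\leq l\leq m$.
In the latter we move one derivative off $h$ by integrating by parts.
This defines the extension and proves \eqref{bBound}.
Formula \eqref{bConst} is clear for smooth $h$, and follows in general by approximation.

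Since $\Lambda u\perp u$, \eqref{EL} gives $b(u,u)=0$.
For small $|t|$ the same is true of $u_t(x)=u(e^tx)$.
By symmetry,
\begin{equation*}
b\big(u_t+u,\ t^{-1}(u_t-u)\big)=0 .
\end{equation*}
Near the support of $\psi$ the first argument tends to $2u$ in $H^m$, and the second tends to $x\cdot Du$ in $H^{m-1}$, as $t\to0$.
We pass to the limit using \eqref{bBound}.
\end{proof}

As a first application, we linearize at a constant map.

\begin{lemma}\label{ApproxLem}
For each $\theta\in(0,\frac12]$ there is an $\eps(\theta)>0$ such that the following holds.
If $u\in H^m(B_1;\Sp)$ is weakly polyharmonic, has base point $p$, and satisfies $\Theta(1)\leq\eps(\theta)$, then there is a function $h$ with
\begin{equation*}
\|h\|^2_{C^m(B_{1/2})}\leq C\Theta(1)
\quad\text{and}\quad
\|u-p-h\|^2_{H^{m-1}(B_1)}\leq\theta^n\Theta(1).
\end{equation*}
The constant $C$ does not depend on $\theta$.
\end{lemma}

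\begin{proof}
Consider any sequence of such maps $u_i$, with base points $p_i$, for which $\Theta(1)=\eps_i^2$ is positive and tends to zero.
The functions $v_i=(u_i-p_i)/\eps_i$ satisfy $\|v_i\|_{H^m(B_1)}\leq C$.
Along a subsequence $p_i\to p$, and $v_i\to v$ weakly in $H^m(B_1)$ and strongly in $H^{m-1}(B_1)$.
From $|u_i|=1$ we get $2p_i\cdot v_i=-\eps_i|v_i|^2$, so $p\cdot v=0$.
From $b(u_i,u_i)=0$ we get $2b(p_i,v_i)=-\eps_ib(v_i,v_i)$, so $\Delta^m(v\cdot\Lambda p)=0$ by \eqref{bBound} and \eqref{bConst}.
The vectors $\Lambda p$ span $p^\perp$.
Hence $\Delta^mv=0$, and interior estimates give $\|v\|_{C^m(B_{1/2})}\leq C$.
Thus the conclusion holds for $u_i$, with $h=\eps_iv$, far along the subsequence.
This proves the lemma by contradiction.
\end{proof}

\section{Stationary maps in the logarithmic variable}\label{LogSect}

We now regard a map on $B_1$ as an orbit parameterized by $s=\log|x|$.

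Let $\cC=\R\times S^{n-1}$ and $L=-\Delta_{S^{n-1}}$.
The eigenvalues of $L$ are $\lambda_k=k(k+n-2)$, $k\in\N_0$.
If $F(s,\omega)=f(e^s\omega)$, then $(-\Delta)^mf=e^{-2ms}P(\ps,L)F$, where
\begin{equation}\label{PDef}
P(z,\lambda)=\prod_{j=0}^{m-1}\big(\lambda-(z-2j)(z-2j+n-2)\big).
\end{equation}
On the $k$-th eigenspace this polynomial has real roots:
\begin{equation}\label{PFactor}
P_k(z):=P(z,\lambda_k)=\prod_{j=0}^{m-1}(k+2j-z)(k+d+2j+z).
\end{equation}
Factorizations of this kind are classical; see \cite{Koenig} for a recent use in the radial case.
Define the polynomial $R$ and the functions $Q_k$ by
\begin{equation*}
P(z,\lambda)=P(0,\lambda)-zR(z,\lambda),
\qquad
Q_k(\xi)=\operatorname{Re}R(i\xi,\lambda_k).
\end{equation*}
Thus $Q_k$ is even, and $Q_k(\xi)=-\xi^{-1}\operatorname{Im}P_k(i\xi)$ for $\xi\neq0$.
We also write $P$ and $R$ for the operators $P(\ps,L)$ and $R(\ps,L)$, which have orders $2m$ and $2m-1$.
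Finally, we fix $\nu=2m+n$.

\begin{lemma}\label{SymbolLem}
There are $c_0>0$ and $A\geq0$ such that, for all $\xi\in\R$ and $k\in\N_0$,
\begin{equation}\label{Symbol}
Q_k(\xi)+A\,(1+\xi^2+\lambda_k)^{-\nu}|P_k(i\xi)|^2\geq c_0(1+\xi^2+\lambda_k)^{m-1}.
\end{equation}
If $(m,n)$ is not resonant, then we may take $A=0$.
\end{lemma}

\begin{proof}
At $z=i\xi$ the $j$-th factor in \eqref{PDef} is $\xi^2+\lambda-i\xi(n-2-4j)$ plus a real constant, and $\sum_j(n-2-4j)=md$.
Hence $\operatorname{Re}R(i\xi,\lambda)$ equals $md(\xi^2+\lambda)^{m-1}$ plus a polynomial of degree at most $m-2$ in $(\xi^2,\lambda)$.
So, for small $c_0$, \eqref{Symbol} holds with $A=0$ outside a compact subset $K$ of $\R\times\N_0$.
It remains to make the left hand side positive on $K$.

By \eqref{PFactor}, $Q_k(0)=-P_k'(0)$ is given by
\begin{equation*}
Q_0(0)=d\prod_{j=1}^{m-1}2j(d+2j),
\qquad
Q_k(0)=P_k(0)\sum_{j=0}^{m-1}\Big(\frac1{k+2j}-\frac1{k+d+2j}\Big)\quad(k\geq1).
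\end{equation*}
These numbers are positive.
Also, $P_k(i\xi)$ vanishes only if $\xi=0$ and $k=0$.
Hence $|P_k(i\xi)|$ has a positive lower bound on the compact set of $(\xi,k)\in K$ with $Q_k(\xi)\leq0$, and a large $A$ will do.

For $\xi>0$, \eqref{PFactor} gives $P_k(i\xi)=|P_k(i\xi)|e^{-i\gamma_k(\xi)}$, where
\begin{equation}\label{PhaseInt}
\gamma_k(\xi)=\sum_{j=0}^{m-1}\int_{k+2j}^{k+2j+d}\frac{\xi}{\xi^2+t^2}\,dt .
\end{equation}
We have $0<\gamma_k\leq\gamma_0=\gamma$, and $\gamma(\xi)\to0$ as $\xi\to\infty$.
If $(m,n)$ is not resonant, then $\gamma<\pi$ by continuity.
In that case $Q_k(\xi)=\xi^{-1}|P_k(i\xi)|\sin\gamma_k(\xi)>0$ for all $\xi>0$ and $k$, so $A=0$ suffices.
\end{proof}

The heart of the paper is the next theorem.
It says that a sphere-valued stationary map which is close to a constant at one scale is close to a constant at every smaller scale, whether or not $(m,n)$ is resonant.

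\begin{theorem}\label{TrapThm}
There is an $\eps_0>0$ such that every stationary $u\in H^m(B_1;\Sp)$ with $\Theta(1)\leq\eps_0$ satisfies \eqref{Mono}.
\end{theorem}

\subsection*{Strategy}
Put $U(s,\omega)=u(e^s\omega)$ and $W=\ps U$.
For harmonic maps $P=L-\ps^2-(n-2)\ps$.
One may then picture $U$ as a constrained particle with friction coefficient $n-2$, and the monotonicity formula is its energy balance.
For general $m$ the friction coefficient is $Q_k(\xi)$, and depends on the frequency.
In the resonant case it vanishes somewhere, and the particle can circle the target forever.
However, the linear equation $PW=0$ has only real exponents, so such motion should be impossible near a constant map.

To bound $\Theta$ at the scale $e^{-J}$, knowing that it is small at all larger scales, we use three ingredients.

{\bf Dissipation.}
A weighted energy balance controls $\Theta(e^{-J})$ and $W$.
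By \eqref{Symbol}, the only loss is a very weak norm of $PW$.

{\bf Large scales.}
By Lemma \ref{ConsLem}, this weak norm is at most $C\Theta^{1/2}$ times the norm of $W$ that the energy balance controls.
Because this bound is linear in $W$, the loss can be absorbed, however many scales lie between $1$ and $e^{-J}$.

{\bf Small scales.}
Below $e^{-J}$ we do not yet know that $\Theta$ is small.
We show that it grows more slowly than the weight decays, so that these scales contribute only a quadratic error.

\section{Dissipation and trapping}\label{TrapSect}

Here we prove Theorems \ref{TrapThm} and \ref{MainMono}.
In this section $u\in H^m(B_1;\cN)$ is stationary, and $U$ and $W$ are as above.
Note that $W$ corresponds to $x\cdot Du$.
For $j\in\N_0$ we set $Z_j=(-j-2,-j)\times S^{n-1}$ and
\begin{equation*}
\Theta_j=\Theta(e^{-j}),\qquad
w_j=\|W\|^2_{H^{m-1}(Z_j)},\qquad
\tau_j=\int_{-j-2}^{-j}\|P(0,L)^{1/2}U(s)\|^2_{L^2(S^{n-1})}\,ds .
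\end{equation*}
The sum in \eqref{Mono} is comparable to $\sum_jw_j$.
By \eqref{PFactor}, $P_k(0)$ is comparable to $\lambda_k^m$ for all $k\geq0$.
Hence
\begin{equation}\label{Compare}
w_j+\tau_j\leq C\Theta_j
\quad\text{and}\quad
\Theta_J\leq C\sum_{j\geq J}e^{-d(j-J)}(w_j+\tau_j).
\end{equation}
For the second inequality, note that for $1\leq l\leq m$ the tensor $|x|^lD^lu$ is a combination, with bounded coefficients, of derivatives of $U$ of orders between $1$ and $l$.
In $L^2(Z_j)$, those containing $\ps$ are controlled by $w_j$, and the others by $\tau_j$ through elliptic estimates on $S^{n-1}$.
Then use $r^{2l-n}\leq(|x|/r)^d|x|^{2l-n}$ on $B_r$.

We write $\|G\|_l=\|(1-\ps^2+L)^{l/2}G\|_{L^2(\cC)}$ for the Sobolev norms on $\cC$, and $\langle\cdot,\cdot\rangle$ for the $L^2(\cC)$ pairing.
The space $H^{-\nu}(Z_j)$ is the dual of $H^\nu_0(Z_j)$.

\subsection*{Dissipation}
The following energy balance is valid for every target.

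\begin{lemma}\label{DissLem}
There is a $\beta=\beta(m,n)\in(0,1]$ such that, for all $J\in\N_0$,
\begin{equation*}
\Theta_J+\sum_{j\geq0}\zeta_jw_j\leq C\Theta_0+CA\sum_{j\geq1}\zeta_j\|PW\|^2_{H^{-\nu}(Z_j)},
\end{equation*}
where $\zeta_j=\min\{1,e^{-\beta(j-J)}\}$, $A$ is taken from Lemma \ref{SymbolLem}, and $C$ does not depend on $J$.
\end{lemma}

\begin{proof}
For $\beta\in(0,1]$ to be chosen, put
\begin{equation*}
\zeta(s)=\frac1{1+e^{-\beta(s+J)}},\qquad g=\sqrt\zeta,\qquad X(x)=\zeta(\log|x|)\,|x|^{-d}x .
\end{equation*}
Then $\zeta'=\beta\zeta(1-\zeta)$.
The function $a=g'/g=\frac\beta2(1-\zeta)$ satisfies $|a^{(l)}|\leq C(l)\beta$ for all $l\geq0$, and
\begin{equation}\label{XBound}
|D^lX|\leq C\,\zeta(\log|x|)\,|x|^{1-d-l}\quad\text{for }l\leq m .
\end{equation}

{\bf Step 1: a linear inequality.}
Let $F\in C^\infty_c(\cC;\R^\kappa)$, let $f$ be the corresponding function on $\R^n\setminus\{0\}$, and set $G=g\,\ps F$.
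By \eqref{SXSmooth},
\begin{equation}\label{Balance}
\frac12S_X(f)=-\langle PF,\zeta\,\ps F\rangle
=\frac12\int\zeta'\,\|P(0,L)^{1/2}F\|^2_{L^2(S^{n-1})}\,ds+\langle gR(g^{-1}G),G\rangle .
\end{equation}
We have $g\,\ps\, g^{-1}=\ps-a$.
So $gRg^{-1}-R$ and $gPg^{-1}-P$ are differential operators of orders at most $2m-2$ and $2m-1$, whose coefficients are $O(\beta)$ together with all their derivatives.
They map $H^{m-1}(\cC)$ to $H^{1-m}(\cC)$ and to $H^{-m}(\cC)$, respectively, with norms at most $C\beta$.
Lemma \ref{SymbolLem} and Plancherel's theorem now give
\begin{align*}
c_0\|G\|_{m-1}^2&\leq\langle RG,G\rangle+A\|PG\|_{-\nu}^2\\
&\leq\langle gR(g^{-1}G),G\rangle+2A\|gP\ps F\|^2_{-\nu}+C\beta\|G\|^2_{m-1}.
\end{align*}
We fix $\beta$ so that $C\beta\leq c_0/2$ in the last term.
Together with \eqref{Balance} this yields
\begin{equation}\label{Linear}
c_0\|g\,\ps F\|^2_{m-1}+\int\zeta'\,\|P(0,L)^{1/2}F\|^2_{L^2(S^{n-1})}\,ds
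\leq S_X(f)+4A\|gP\ps F\|^2_{-\nu}.
\end{equation}
The quantity $\|gF\|_m^2$ is comparable to $\sum_{l=0}^m\int\zeta|x|^{2l-n}|D^lf|^2\dx$.
Every term in \eqref{Linear} is continuous with respect to this norm; for $S_X(f)$ this follows from \eqref{SX} and \eqref{XBound}.
By density, \eqref{Linear} holds whenever $gF\in H^m(\cC)$.

{\bf Step 2: stationarity.}
Let $p$ be a base point of $u$, and let $\chi\in C^\infty_c(B_1)$ equal one on $B_{1/e}$.
We take $f=\chi(u-p)$.
As $\zeta\leq e^{\beta J}|x|^\beta$, \eqref{Crude} shows that $gF\in H^m(\cC)$.
Put $\chi_1(x)=\chi(ex)$.
For small $\sigma>0$ the field $(\chi_1(x)-\chi_1(x/\sigma))X(x)$ is smooth and compactly supported in $B_{1/e}$, where $f=u-p$.
It satisfies \eqref{XBound} uniformly in $\sigma$.
Hence \eqref{Inner} and dominated convergence give $S_{\chi_1X}(f)=0$, and so
\begin{equation*}
S_X(f)=S_{(1-\chi_1)X}(f)\leq C\|f\|^2_{H^m(B_1)}\leq C\Theta_0 .
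\end{equation*}

{\bf Step 3: localization.}
On $Z_j$ the weight $\zeta$ is comparable to $\zeta_j$.
For $j\geq1$ we have $F=U-p$ on $Z_j$, and for $j\geq J$ we have $\zeta'\geq\beta\zeta/2$ on $Z_j$.
The left hand side of \eqref{Linear} is therefore at least
\begin{equation*}
c\sum_{j\geq1}\zeta_jw_j+c\sum_{j\geq\max\{J,1\}}\zeta_j\tau_j .
\end{equation*}
Next, take a partition of unity in $s$, with uniformly bounded derivatives, subordinate to the sets $\{s>-2\}$ and $Z_j$, $j\geq1$.
Split a test function accordingly, and apply the Cauchy--Schwarz inequality.
Since $\|F\|^2_{H^m(\{s>-2\})}\leq C\Theta_0$ and $\nu\geq m+1$, we find
\begin{equation*}
\|gP\ps F\|^2_{-\nu}\leq C\Theta_0+C\sum_{j\geq1}\zeta_j\|PW\|^2_{H^{-\nu}(Z_j)} .
\end{equation*}
We insert these bounds into \eqref{Linear}, and add $w_0+\tau_0\leq C\Theta_0$.
The lemma now follows from \eqref{Compare}, because $\beta\leq d$.
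\end{proof}

\subsection*{Large scales}
For sphere-valued maps, $W$ almost solves the linear equation at those scales where $\Theta$ is small.

\begin{lemma}\label{LargeLem}
If $\cN=\Sp$, then $\|PW\|^2_{H^{-\nu}(Z_j)}\leq C\Theta_jw_j$ for all $j\in\N_0$.
\end{lemma}

\begin{proof}
By scaling we may take $j=0$.
Let $G=\{e^{-2}<|x|<1\}$, $h=x\cdot Du$, and let $p$ be a base point of $u$.
Given $\Psi\in C^\infty_c(Z_0;\R)$ with $\|\Psi\|_{H^\nu}\leq1$, set $\psi(x)=|x|^{-d}\Psi(\log|x|,x/|x|)$.
Sobolev's inequality gives $\|\psi\|_{C^{2m}}\leq C$.
For every unit vector $q\in\R^\kappa$,
\begin{equation}\label{Tested}
\langle q\cdot PW,\Psi\rangle=\int_G(h\cdot q)\,(-\Delta)^m\psi\dx .
\end{equation}
If $q\perp p$, then $q=\Lambda p$ with $\Lambda=q\otimes p-p\otimes q$.
By Lemma \ref{ConsLem} the integral in \eqref{Tested} then equals $b(p,h)=-b(u-p,h)$.
If $q=p$, then $h\cdot q=-h\cdot(u-p)$, because $h\perp u$.
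In both cases the integral is at most
\begin{equation*}
C\|u-p\|_{H^m(G)}\|h\|_{H^{m-1}(G)}\leq C\Theta_0^{1/2}w_0^{1/2}
\end{equation*}
in absolute value.
\end{proof}

\subsection*{Small scales}
For sphere-valued maps we can remove the additive constant from the growth bound in \eqref{Crude}.

\begin{lemma}\label{SmallLem}
If $\cN=\Sp$, then $\Theta(r)\leq C(\delta)r^{-\delta}\Theta(1)$ for all $\delta,r\in(0,1]$.
\end{lemma}

\begin{proof}
Let $\theta\in(0,\frac12]$, and suppose first that $\Theta(1)\leq\eps(\theta)$.
With $\rho=(|x|^2+\theta^2)^{1/2}$ we have $\rho^{\delta/2-n}\leq\min\{\theta^{-n},|x|^{\delta/2-n}\}$.
Lemma \ref{ApproxLem} therefore gives
\begin{equation*}
\int_{B_{1/2}}\rho^{\delta/2-n}|u-p|^2\dx\leq C(\delta)\Theta(1).
\end{equation*}
Lemma \ref{WeightLem}, applied to $u-p$ with $\delta/2$ in place of $\delta$, yields $\Theta(\theta)\leq C(\delta)\theta^{-\delta/2}\Theta(1)$.
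We fix $\theta=\theta(\delta)$ so small that this implies $\Theta(\theta)\leq\theta^{-\delta}\Theta(1)$.

Now let $u$ be arbitrary, and let $i\in\N_0$ be the first index with $\Theta(\theta^i)>\eps(\theta)$.
By scaling and iteration, $\Theta(\theta^l)\leq\theta^{-l\delta}\Theta(1)$ for $l\leq i$.
In view of \eqref{Doubling} this proves the lemma for $r\geq\theta^i$, and for all $r$ if there is no such index.
For $r<\theta^i$ we apply \eqref{Crude} to $u(\theta^i\,\cdot)$:
\begin{equation*}
\Theta(r)\leq C(\delta)\Big(\frac{r}{\theta^i}\Big)^{-\delta}\Big(1+\frac1{\eps(\theta)}\Big)\Theta(\theta^i)\leq C(\delta)r^{-\delta}\Theta(1).\qedhere
\end{equation*}
\end{proof}

\subsection*{Proof of Theorem \ref{TrapThm}}
We apply Lemma \ref{SmallLem} to $u(e^{-J}\,\cdot)$ with $\delta=\beta/4$.
Since $w_j\leq C\Theta_j$,
\begin{equation*}
\sum_{j>J}\zeta_j\Theta_jw_j\leq C\sum_{j>J}e^{-\beta(j-J)}e^{\beta(j-J)/2}\,\Theta_J^2\leq C\Theta_J^2 .
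\end{equation*}
Lemmas \ref{DissLem} and \ref{LargeLem} therefore provide a constant $C_1\geq1$ such that, for all $J$,
\begin{equation*}
\Theta_J+\sum_{j=0}^Jw_j\leq C_1\Theta_0+C_1\Big(\Theta_J^2+\sum_{j=0}^J\Theta_jw_j\Big).
\end{equation*}
Let $\eps_0=(4e^nC_1^2)^{-1}$ and $\Theta_0\leq\eps_0$.
Suppose that $\Theta_j\leq(2C_1)^{-1}$ for all $j\leq J$, as is the case for $J=0$.
Then the last bracket can be absorbed, and
\begin{equation}\label{Trapped}
\Theta_J+\sum_{j=0}^Jw_j\leq2C_1\Theta_0 .
\end{equation}
By \eqref{Doubling}, $\Theta_{J+1}\leq2e^nC_1\eps_0=(2C_1)^{-1}$.
Hence \eqref{Trapped} holds for all $J$ by induction.
Together with \eqref{Doubling} it gives \eqref{Mono}.
\qed

\subsection*{Proof of Theorem \ref{MainMono}}
Here $A=0$, so Lemma \ref{DissLem} gives $\Theta_J+\sum_{j\leq J}w_j\leq C\Theta_0$ for all $J$.
This implies \eqref{Mono}.
In particular, the maps $u_r=u(r\,\cdot)$ are bounded in $H^m(B_T)$ for each $T>0$ as $r\to0$, so tangent maps exist.
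They are homogeneous of degree zero because
\begin{equation*}
\int_{B_T}|x|^{-n}|x\cdot Du_r|^2\dx=\int_{B_{rT}}|x|^{-n}|x\cdot Du|^2\dx ,
\end{equation*}
and the right hand side tends to zero with $r$.
\qed

\section{Partial regularity and winding minimizers}\label{RegSect}

It remains to prove Theorems \ref{MainRegularity} and \ref{MainWinding}.
For the first of these we must improve smallness of $\Theta$ to decay.
Let
\begin{equation*}
\Theta^\flat(r)=\sum_{j=1}^{m-1}r^{2j-n}\int_{B_r}|D^ju|^2\dx
\end{equation*}
be the lower order part of $\Theta(r)$.
Lemma \ref{ApproxLem} gives decay of this part, and the next lemma transfers it to the top order.

\begin{lemma}\label{CaccLem}
If $u\in H^m(B_1;\Sp)$ is stationary and $\Theta(1)\leq8^{-n}\eps_0$, then
\begin{equation*}
\Theta(1/4)\leq C\big(\Theta(1)^{3/2}+\Theta(1)^{1/2}\Theta^\flat(1)^{1/2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
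Write $\eps^2=\Theta(1)$ and $\ell^2=\Theta^\flat(1)$, so that $\ell\leq\eps\leq1$.
Let $p$ be a base point, and let $f=\chi(u-p)$, where $\chi\in C^\infty_c(B_{3/4};[0,1])$ equals one on $B_{1/2}$.
Then $|f|\leq2$, $\|f\|_{H^m}\leq C\eps$, and $\|f\|_{H^{m-1}}\leq C\ell$.

{\bf Step 1: bounds for $f$.}
By \eqref{Doubling} and Theorem \ref{TrapThm}, $\Theta(y,r)\leq C\eps^2$ for $y\in B_{7/8}$ and $r\leq\frac18$.
For such balls, Poincar\'e's inequality on dyadic scales gives $r^{-n}\int_{B_r(y)}|u-p|^2\dx\leq C\eps^2\log^2(1/r)$.
It follows that
\begin{equation*}
r^{2j-n}\int_{B_r(y)}|D^jf|^2\dx\leq C\eps^2
\quad\text{for all }y\in\R^n,\ r>0,\ 1\leq j\leq m .
\end{equation*}
In particular, $[f]_{BMO}\leq C\eps$.
Next we use Hedberg's argument \cite{Hedberg}.
Let $M$ be the Hardy--Littlewood maximal function of $|D^mf|$.
For $1\leq j<m$ and $t>0$, splitting the integral at $|x-y|=t$ gives
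\begin{equation*}
|D^jf(x)|\leq C\int|x-y|^{m-j-n}|D^mf(y)|\,dy\leq C\big(t^{m-j}M(x)+t^{-j}\eps\big).
\end{equation*}
Optimizing in $t$, we get $|D^jf|\leq C\eps^{1-j/m}M^{j/m}$.
By the maximal theorem,
\begin{equation}\label{fBounds}
\|D^jf\|_{L^{2m/j}}\leq C\eps\quad\text{for }1\leq j\leq m .
\end{equation}
Hence $\|D^if*D^jf\|_{L^2}\leq C\eps^2$ whenever $i,j\geq1$ and $i+j\leq m$.
Differentiating $|u|^2=1$ we find
\begin{equation}\label{Normal}
u\cdot D^mu=\sum_{j=1}^{m-1}D^ju*D^{m-j}u,
\end{equation}
and so $\|u\cdot D^mu\|_{L^2(B_{1/2})}\leq C\eps^2$.

Fix $\eta\in C^\infty_c(B_{1/2};[0,1])$ with $\eta=1$ on $B_{1/4}$.
On its support $u=p+f$.
We write $a\approx a'$ if $|a-a'|\leq C(\eps^3+\eps\ell)$.

{\bf Step 2: a first test function.}
The field $\varphi=\eta(f+(p\cdot f)u)$ is tangent to the sphere at $u$, since $(u+p)\cdot(u-p)=0$.
By Step 1, up to an error of $L^2$ norm at most $C(\eps^2+\ell)$,
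\begin{equation*}
D^m\varphi=\eta\big((p\cdot u)D^mu+(p\cdot D^mu)\,u\big).
\end{equation*}
Thus \eqref{EL} and the bound for $u\cdot D^mu$ give
\begin{equation}\label{Half1}
\int\eta\,(p\cdot u)|D^mu|^2\dx\approx0 .
\end{equation}

{\bf Step 3: a second test function.}
Let $\cR=D\Delta^{-1}\dv$ be the projection onto gradient fields on $\R^n$.
Its entries are products of two Riesz transforms.
It is bounded on $L^q$ for $1<q<\infty$.
By the theorem of Coifman, Rochberg, and Weiss \cite{CRW}, its commutator with multiplication by a function $a$ has norm at most $C[a]_{BMO}$ on $L^2$.

For $1\leq i,j\leq\kappa$, define $\psi^{ij}$ by $D\psi^{ij}=\cR(f^iDf^j)$ and $\int_{B_1}\psi^{ij}\dx=0$.
Leibniz' rule, \eqref{fBounds}, and Poincar\'e's inequality show that
\begin{equation}\label{psiBounds}
\|D^l(\eta\psi^{ij})\|_{L^{2m/l}}\leq C\eps\quad(1\leq l\leq m),
\qquad
\|\psi^{ij}\|_{H^{m-1}(B_1)}\leq C(\ell+\eps^2).
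\end{equation}
For $|\alpha|=m-1$, the field $\p^\alpha(f^iDf^j)$ differs from $f^iD\p^\alpha f^j$ by at most $C\eps^2$ in $L^2$.
Since $\cR$ fixes $D\p^\alpha f^j$, the commutator estimate gives $\|D^m\psi^{ij}-f^iD^mf^j\|_{L^2}\leq C\eps^2$.
Therefore,
\begin{equation}\label{psiTop}
\|D^m(\eta\psi^{ij})-\eta f^iD^mu^j\|_{L^2}\leq C(\ell+\eps^2).
\end{equation}

For $\psi\in C^\infty_c(B_{1/2})$, we test \eqref{EL} with $\psi(u^ie_j-u^je_i)$.
The terms in which $\psi$ is not differentiated cancel, which leaves
\begin{equation*}
\int D^m\psi\cdot(u^iD^mu^j-u^jD^mu^i)\dx=\sum_{l=1}^{m-1}\int D^l\psi*D^{m-l}u*D^mu\dx .
\end{equation*}
Both sides are continuous in the norm $\sum_{l=1}^m\|D^l\psi\|_{L^{2m/l}}$.
By mollification we may therefore take $\psi=\eta\psi^{ij}$.
The right hand side is then $O(\eps^3)$ by \eqref{fBounds} and \eqref{psiBounds}.
Using \eqref{psiTop} and summing over $i$ and $j$, we obtain
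\begin{equation}\label{Half2}
\int\eta\,(f\cdot u)|D^mu|^2\dx\approx\int\eta\,(f\cdot D^mu)\cdot(u\cdot D^mu)\dx\approx0 .
\end{equation}

On the support of $\eta$ we have $(p+f)\cdot u=1$.
Adding \eqref{Half1} and \eqref{Half2} thus gives $\int\eta|D^mu|^2\dx\approx0$.
Since $\Theta^\flat(1/4)\leq C\ell^2\leq C\eps\ell$, the lemma follows.
\end{proof}

\begin{lemma}\label{DecayLem}
There are $\theta_1\in(0,1)$ and $\eps_1>0$ such that $\Theta(\theta_1)\leq\frac12\Theta(1)$ for every stationary $u\in H^m(B_1;\Sp)$ with $\Theta(1)\leq\eps_1$.
\end{lemma}

\begin{proof}
Let $\theta\in(0,\frac12]$, and let $\Theta(1)$ be small in terms of $\theta$.
Theorem \ref{TrapThm} gives $\Theta(\theta)\leq C\Theta(1)$, and Lemma \ref{ApproxLem} gives $\Theta^\flat(\theta)\leq C\theta^2\Theta(1)$.
Neither constant depends on $\theta$.
Applying Lemma \ref{CaccLem} to $u(\theta\,\cdot)$, we find
\begin{equation*}
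\Theta(\theta/4)\leq C\big(\Theta(1)^{1/2}+\theta\big)\Theta(1).
\end{equation*}
Choose first $\theta$, and then $\eps_1$, sufficiently small, and set $\theta_1=\theta/4$.
\end{proof}

Any positive rate of decay implies smoothness.
Statements of this kind are familiar, compare \cite{CWY,GS}, and we give a proof in the Appendix.

\begin{lemma}\label{SmoothLem}
Let $u\in H^m(\Omega;\Sp)$ be weakly polyharmonic, and let $\alpha>0$.
Suppose that
\begin{equation}\label{Halpha}
r^{2m-n}\int_{B_r(y)}|D^mu|^2\dx=O(r^{2\alpha})\quad\text{as }r\to0,
\end{equation}
locally uniformly in $y\in\Omega$.
Then $u\in C^\infty(\Omega)$.
\end{lemma}

\subsection*{Proof of Theorem \ref{MainRegularity}}
Let $\eps_*=2^{-n}\eps_1$.
We may assume that $B_r(y)=B_1$.
By \eqref{Doubling}, $\Theta(z,\frac12)\leq\eps_1$ for all $z\in B_{1/2}$.
Iterating Lemma \ref{DecayLem} about $z$ gives $\Theta(z,t)\leq Ct^{2\alpha}$ for $t\leq\frac12$, where $\theta_1^{2\alpha}=\frac12$.
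By Lemma \ref{SmoothLem}, $u$ is smooth in $B_{1/2}$.

Now let $\Sigma$ be the complement in $\Omega$ of the largest open set on which $u$ is smooth.
If $y\in\Sigma$, then $\Theta(y,r)>\eps_*$ for all small $r$.
By \eqref{GN}, the function $V=\sum_{j=1}^m|D^ju|^{2m/j}$ is locally integrable, and H\"older's inequality gives
\begin{equation*}
\Theta(y,r)\leq C\sum_{j=1}^m\Big(r^{-d}\int_{B_r(y)}V\dx\Big)^{j/m}.
\end{equation*}
Hence $\limsup_{r\to0}r^{-d}\int_{B_r(y)}V\dx>0$ for each $y\in\Sigma$.
For a locally integrable $V$ and $d<n$, the set of points with this property has $\cH^d$ measure zero, see \cite[Section 2.4.3]{EG}.
\qed

\subsection*{Proof of Theorem \ref{MainWinding}}
We identify the first two coordinates with $\mathbf{C}$, so that $u=|x|^{i\xi}$.
By \eqref{PhaseInt} and \eqref{Phase}, $P_0(i\xi)=-\mu$ for some $\mu>0$.
Hence
\begin{equation}\label{Spiral}
(-\Delta)^mu=-\mu|x|^{-2m}u
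\end{equation}
away from the origin.
Since $|D^ju|\leq C(j,\xi)|x|^{-j}$ and $n>2m$, we have $u\in H^m\cap W^{2m,1}(B_1)$.
So \eqref{Spiral} holds in $B_1$ in the sense of distributions.
It may be tested with any $\varphi\in H^m_0(B_1)$, by Rellich's inequality $\||x|^{-m}\varphi\|_{L^2}\leq C\|D^m\varphi\|_{L^2}$.

Let $v$ be a competitor.
As $|u|=|v|=1$, we have $2u\cdot(v-u)=-|v-u|^2$.
Therefore,
\begin{align*}
E_m(v;B_1)-E_m(u;B_1)
&=\int_{B_1}\big(|D^m(v-u)|^2+2D^mu\cdot D^m(v-u)\big)\dx\\
&=\int_{B_1}\big(|D^m(v-u)|^2+\mu|x|^{-2m}|v-u|^2\big)\dx,
\end{align*}
which is positive unless $v=u$.
The remaining claims follow from $|x\cdot Du|=\xi$ and $u(rx)=r^{i\xi}u(x)$.
\qed

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Lemma \ref{ListLem}]
We use \eqref{PhaseInt} with $k=0$.
The kernel $K(t)=\xi/(\xi^2+t^2)$ is positive and decreasing on $(0,\infty)$, where its integral is $\pi/2$.
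A pair is resonant exactly when $\gamma(\xi)\geq\pi$ for some $\xi$.
Since $\gamma$ is increasing in each of $m$ and $d$, resonance is preserved when these two parameters are increased.

(1) If $m=2$ or $d\leq4$, then each $t>0$ lies in at most two of the intervals $(2j,2j+d)$, and large $t$ lie in none.
Hence $\gamma<\pi$.

(2) For $m=3$ we have $0<\gamma<3\pi/2$, so resonance means that $Q_0$ has a positive zero.
From $R(z,0)=(2-z)(4-z)(n-6+z)(n-4+z)(n-2+z)$ we compute
\begin{equation*}
Q_0(\xi)=(n-6)\big(3\xi^4-(n^2-24n+68)\xi^2+8(n-2)(n-4)\big).
\end{equation*}
For $n=30$ the bracket is $3\xi^4-248\xi^2+5824$, and $248^2-12\cdot5824<0$.
For $n=31$ it is $3\xi^4-285\xi^2+6264$, which vanishes at $\xi^2=(285\pm\sqrt{6057})/6$.
Monotonicity in $d$ gives (2), and monotonicity in $m$ then gives (3).

(4) Let $d=5$.
As $m\to\infty$, $\gamma(\xi)$ increases to
\begin{equation*}
\int_0^5\sum_{j\geq0}K(t+2j)\,dt\geq\frac52\int_5^\infty K(t)\,dt .
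\end{equation*}
The right hand side tends to $5\pi/4$ as $\xi\to\infty$.
So $(m,2m+5)$ is resonant for large $m$, and (4) follows from (1) and monotonicity in $d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{SmoothLem}]
In this proof all function spaces on $\Omega$ are local.
All estimates are for small $r$ and are locally uniform in $y$, with constants that may depend on $u$.
We write $u_r(x)=u(y+rx)$.

We use the Schauder theorem in H\"older--Zygmund spaces: if $\sigma>0$ is not an integer and $\Delta^mu\in C_*^{\sigma-2m}$, then $u\in C^\sigma$; see \cite[Chapter 13, Section 8]{Taylor}.
For $\sigma<2m$, the usual description of $C_*^{\sigma-2m}$ by rescaled test functions shows that the hypothesis holds if
\begin{equation}\label{Weak}
\Big|\int u_r\cdot\Delta^m\varphi\dx\Big|\leq Cr^\sigma\|\varphi\|_{C^m}
\quad\text{for all }\varphi\in C^\infty_c(B_1;\R^\kappa).
\end{equation}

Let $\varphi\in H^m\cap L^\infty$ have compact support.
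Testing \eqref{EL} with $\varphi-(\varphi\cdot u)u$ and using \eqref{Normal}, we get
\begin{equation}\label{Structure}
\int D^mu\cdot D^m\varphi\dx=\sum_{l=0}^m\int G_l[u]\cdot D^l\varphi\dx,
\end{equation}
where
\begin{equation*}
G_l[u]=D^mu*D^{m-l}(u\otimes u)\quad(l<m),
\qquad
G_m[u]=\sum_{j=1}^{m-1}u*D^ju*D^{m-j}u .
\end{equation*}
The same identity holds for $u_r$.

Suppose that \eqref{Halpha} holds for a non-integer $\alpha\in(0,m)$.
Then \eqref{Weak} holds with $\sigma=\alpha$, so $u\in C^\alpha$.
We apply \eqref{GN} to $u_r$ minus its Taylor polynomial of degree $\lfloor\alpha\rfloor$ at the origin.
This gives $\|D^ju_r\|_{L^{2m/j}(B_1)}\leq Cr^{\min\{j,\alpha\}}$ for $1\leq j\leq m$.
With $\alpha'=\alpha+\min\{1,\alpha\}$, H\"older's inequality yields
\begin{equation}\label{GBounds}
\|G_l[u_r]\|_{L^{2m/(2m-l)}(B_1)}\leq
\begin{cases}
Cr^{\alpha'}&\text{if }l<m,\\
Cr^{\min\{\alpha',m\}}&\text{if }l=m.
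\end{cases}
\end{equation}
Let $0<\delta<\min\{1,\alpha,m-\alpha\}$ be such that $\alpha+\delta$ is not an integer.
By \eqref{Structure} and \eqref{GBounds}, \eqref{Weak} holds with $\sigma=\alpha+\delta$, so $u\in C^{\alpha+\delta}$.
Let $v$ be $u_r$ minus its Taylor polynomial of degree $\lfloor\alpha+\delta\rfloor<m$.
On $B_1$ we have $D^mv=D^mu_r$, and by interpolation
\begin{equation*}
\|v\|_{L^\infty}\leq Cr^{\alpha+\delta},\qquad
\|v\|_{H^m}\leq Cr^\alpha,\qquad
\|v\|_{H^{m-1}}\leq Cr^{\alpha+\delta/m}.
\end{equation*}
We test \eqref{Structure} for $u_r$ with $\varphi=\eta v$, where $\eta\in C^\infty_c(B_1;[0,1])$ equals one on $B_{1/2}$.
By \eqref{GN} and \eqref{GBounds},
\begin{equation*}
\int_{B_{1/2}}|D^mu_r|^2\dx\leq C\|v\|_{H^m}\|v\|_{H^{m-1}}+Cr^{2\alpha+\delta}\leq Cr^{2\alpha+\delta/m}.
\end{equation*}
Thus \eqref{Halpha} holds with $\alpha+\delta/(2m)$ in place of $\alpha$.
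This gain can be taken bounded below on compact subsets of $(0,m)$, so \eqref{Halpha} holds for every $\alpha<m$.

In particular, $u\in C^{m-1/2}$, and hence $G_m[u]\in C^{1/2}$.
In \eqref{Structure} we may replace $G_m[u_r](x)$ by $G_m[u_r](x)-G_m[u_r](0)$, which is $O(r^{m+1/2})$.
For $l<m$ we use \eqref{GBounds} with $\alpha=m-\frac12$.
This gives \eqref{Weak} with $\sigma=m+\frac12$, so $u\in C^{m+1/2}$.

Finally, suppose that $u\in C^{k+1/2}$ for an integer $k\geq m$.
Then $G_l[u]\in C^{k-m+1/2}$ for $l<m$, and $G_m[u]\in C^{k-m+3/2}$.
By \eqref{Structure}, $\Delta^mu\in C_*^{k+3/2-2m}$, so $u\in C^{k+3/2}$.
The lemma follows by induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Angelsberg}
G.~Angelsberg.
\newblock A monotonicity formula for stationary biharmonic maps.
\newblock {\em Math. Z.}, 252:287--293, 2006.

\bibitem{AP}
G.~Angelsberg and D.~Pumberger.
\newblock A regularity result for polyharmonic maps with higher integrability.
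\newblock {\em Ann. Global Anal. Geom.}, 35:63--81, 2009.

\bibitem{Bethuel}
F.~Bethuel.
\newblock On the singular set of stationary harmonic maps.
\newblock {\em Manuscripta Math.}, 78:417--443, 1993.

\bibitem{Blatt}
S.~Blatt.
\newblock Monotonicity formulas for extrinsic triharmonic maps and the triharmonic Lane--Emden equation.
\newblock {\em J. Differential Equations}, 262:5691--5734, 2017.

\bibitem{CWY}
S.-Y.~A. Chang, L.~Wang, and P.C. Yang.
\newblock A regularity theory of biharmonic maps.
\newblock {\em Comm. Pure Appl. Math.}, 52:1113--1137, 1999.

\bibitem{CRW}
R.R. Coifman, R.~Rochberg, and G.~Weiss.
\newblock Factorization theorems for Hardy spaces in several variables.
\newblock {\em Ann. of Math. (2)}, 103:611--635, 1976.

\bibitem{Cooper}
M.K. Cooper.
\newblock Critical $O(d)$-equivariant biharmonic maps.
\newblock arXiv:1309.2330, 2013.

\bibitem{Evans}
L.C. Evans.
\newblock Partial regularity for stationary harmonic maps into spheres.
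\newblock {\em Arch. Rational Mech. Anal.}, 116:101--113, 1991.

\bibitem{EG}
L.C. Evans and R.F. Gariepy.
\newblock {\em Measure theory and fine properties of functions}.
\newblock CRC Press, Boca Raton, 1992.

\bibitem{Frehse}
J.~Frehse.
\newblock An irregular complex valued solution to a scalar uniformly elliptic equation.
\newblock {\em Calc. Var. Partial Differential Equations}, 33:263--266, 2008.

\bibitem{Gastel}
A.~Gastel.
\newblock Partial regularity of polyharmonic maps to targets of sufficiently simple topology.
\newblock {\em Z. Anal. Anwend.}, 35:397--410, 2016.

\bibitem{GS}
A.~Gastel and C.~Scheven.
\newblock Regularity of polyharmonic maps in the critical dimension.
\newblock {\em Comm. Anal. Geom.}, 17:185--226, 2009.

\bibitem{GSZ}
P.~Goldstein, P.~Strzelecki, and A.~Zatorska-Goldstein.
\newblock On polyharmonic maps into spheres in the critical dimension.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1387--1405, 2009.

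\bibitem{Hedberg}
L.I. Hedberg.
\newblock On certain convolution inequalities.
\newblock {\em Proc. Amer. Math. Soc.}, 36:505--510, 1972.

\bibitem{Helein}
F.~H\'elein.
\newblock R\'egularit\'e des applications faiblement harmoniques entre une surface et une sph\`ere.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 311:519--524, 1990.

\bibitem{JK}
W.~J\"ager and H.~Kaul.
\newblock Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems.
\newblock {\em J. Reine Angew. Math.}, 343:146--161, 1983.

\bibitem{Koenig}
T.~K\"onig.
\newblock Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation.
\newblock arXiv:2612.02331, 2026.

\bibitem{Kozlov}
V.A. Kozlov.
\newblock On Kneser solutions of higher order nonlinear ordinary differential equations.
\newblock {\em Ark. Mat.}, 37:305--322, 1999.

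\bibitem{Price}
P.~Price.
\newblock A monotonicity formula for Yang--Mills fields.
\newblock {\em Manuscripta Math.}, 43:131--166, 1983.

\bibitem{Simon}
L.~Simon.
\newblock Asymptotics for a class of non-linear evolution equations, with applications to geometric problems.
\newblock {\em Ann. of Math. (2)}, 118:525--571, 1983.

\bibitem{Struwe}
M.~Struwe.
\newblock Partial regularity for biharmonic maps, revisited.
\newblock {\em Calc. Var. Partial Differential Equations}, 33:249--262, 2008.

\bibitem{Taylor}
M.E. Taylor.
\newblock {\em Partial differential equations III. Nonlinear equations}.
\newblock Springer, New York, second edition, 2011.

\bibitem{Wang}
C.-Y. Wang.
\newblock Stationary biharmonic maps from $\mathbb{R}^m$ into a Riemannian manifold.
\newblock {\em Comm. Pure Appl. Math.}, 57:419--444, 2004.

\end{thebibliography}
\end{document}
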